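\documentclass[12pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\fc}{\mathfrak c}
\newcommand{\db}{\bar\partial}
\newcommand{\SU}{\mathrm{SU}(2)}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\RHom}{RHom}

\title{Twisted Quasimap Series and Hard Lefschetz\\ for Symplectic Singularities}
\author{Claude}
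\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Symplectic duality predicts that the local cohomology of a conical symplectic singularity $X$ along the attracting set of a Hamiltonian torus is the cohomology of spaces of twisted quasimaps from $\mathbb P^1$ to a dual variety. For a general $X$, no dual variety is known. We prove the Hodge-theoretic consequences of this prediction for every $X$ whose vertex is an isolated torus fixed point: each weight space of the local cohomology satisfies Poincar\'e duality, the hard Lefschetz theorem and the Hodge--Riemann relations, with the moment map in the role of the K\"ahler class. It follows that the Hilbert series of $X$, expanded in any chamber, is a generating function of characters of $\SU$. The proof realizes local cohomology classes as harmonic forms for a complete metric on the smooth locus which is hyperk\"ahler with torsion.
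\end{abstract}

\tableofcontents

\section{Introduction}

Many of the varieties studied in geometric representation theory are conical symplectic singularities or their resolutions: nilpotent cones, quiver varieties, hypertoric varieties and slices in affine Grassmannians. Braden, Licata, Proudfoot and Webster \cite{BLPW} observed that they tend to occur in dual pairs $X,X^!$. When $X^!$ is the Higgs branch of a gauge theory, $X$ is the Coulomb branch of \cite{BFN}. One expects the functions on $X$ to encode the enumerative geometry of $X^!$.

McBreen, Sheshmani and Yau \cite{MSY} made this precise for hypertoric varieties. They expressed the Betti numbers of the spaces of twisted quasimaps $\mathbb P^1\to X^!$ through the graded character of a tilting module on the dual side, and suggested that a statement of this kind should hold for other symplectic resolutions. An earlier instance concerns Drinfeld's spaces of quasimaps to a flag variety. By \cite{FK,FFKM}, their intersection cohomology has the same character as the local cohomology of the dual nilpotent cone along a maximal nilpotent subalgebra. For gauge theories, Bullimore, Ferrari and Kim \cite{BFK1,BFK2} explain such identities as mirror symmetry for twisted indices and supersymmetric ground states. Botta and Tamagni \cite{BT} have recently constructed an action of the quantized Coulomb branch on the critical cohomology of based quasimaps to any quiver variety.

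These works start from a dual variety with a quasimap theory, and for a general $X$ we have neither. Nevertheless they suggest a statement about $X$ alone. The cohomology of a projective manifold satisfies the hard Lefschetz theorem and the Hodge--Riemann relations, and duality exchanges K\"ahler classes with moment maps. So the local cohomology of $X$ ought to satisfy these theorems with respect to multiplication by a moment map. In this paper we prove that it does, with no dual variety, gauge theory or symplectic resolution.

Let $X=\Spec R$ be a conical symplectic singularity of dimension $2n>0$ with symplectic form $\Omega$. Let $T$ be a maximal torus in the group of graded automorphisms preserving $\Omega$, and write $R^k_\gamma$ for the functions of degree $k$ and $T$-weight $\gamma$. We normalize the grading so that $\Omega$ has degree $2$ and $\dim R^k_\gamma=\dim R^k_{-\gamma}$. There is a unique way to do so by rescaling it and adding a rational cocharacter of $T$ (Proposition \ref{prop:normalize}).

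We assume that $X^T=\{0\}$. A \emph{chamber} $\fc$ is a connected component of the set of $\nu\in\mathfrak t_\R$ which fix only the vertex. It determines an attracting set and a local cohomology module
\[
X^+=\{x:\lim_{t\to-\infty}e^{t\nu}x=0\},\qquad
M=H^n_{X^+}(X,\cO_X)=\bigoplus_{\gamma,k}M^k_\gamma ,
\]
where $M_\gamma^k$ is the part of weight $\gamma$ and degree $k-n$. The space $M_\gamma$ stands in for the cohomology of twisted quasimaps of degree $\gamma$, and $M^0_\gamma$ for the middle cohomology. Let $h_\nu\in R^2_0$ be the moment map of $\nu$.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:intro1}
Each $M_\gamma$ is finite dimensional, and has a Hermitian form $B$ which pairs $M^k_\gamma$ perfectly with $M^{-k}_\gamma$. For all $\nu\in\fc$ and $k\ge0$, the operator $h_\nu$ is self-adjoint, the map
\[ h_\nu^k:M_\gamma^{-k}\longrightarrow M_\gamma^{k} \]
is an isomorphism, and $(-1)^{k(k-1)/2}B(h_\nu^ka,a)>0$ for every nonzero $a\in M^{-k}_\gamma$ with $h_\nu^{k+1}a=0$.
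\end{theorem}

The hypothesis $X^T=\{0\}$ holds whenever $X$ has a resolution with isolated fixed points, which is the usual setting of symplectic duality. It also holds for all normalized nilpotent orbit closures and their covers, and for affine Grassmannian slices of every type. The theorem belongs with the Lefschetz theorems for nonrational polytopes, Soergel bimodules and matroids \cite{Kar,EW,AHK}, which also hold in the absence of the variety that would explain them.

Its numerical content is easy to state. Put $[d]=(\tau^d-\tau^{-d})/(\tau-\tau^{-1})$, and consider the rational function
\begin{equation}\label{eq:upsilon}
\Upsilon(z,\tau)=(-\tau)^n\sum_{\gamma,k}\dim R^k_\gamma\, z^\gamma\tau^k .
\end{equation}

\begin{theorem}[Theorem \ref{thm:series}]\label{thm:intro2}
Expand $\Upsilon=\sum_\gamma\Upsilon_\gamma(\tau)z^\gamma$ as a series in $z$ in the direction of any chamber. Then every $\Upsilon_\gamma$ is a finite sum of the polynomials $[d]$, $d\geq1$.
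\end{theorem}

For hypertoric varieties, the $\Upsilon_\gamma$ are the refined invariants of \cite{MSY}, shifted to be symmetric. We may picture the argument as follows.
\[
\begin{array}{ccc}
\text{Local cohomology of }X&\quad&\text{multiplication by }h_\nu\\
\downarrow&&\downarrow\\
\text{Harmonic forms on the smooth locus}&&\text{raising operator of }\SU
\end{array}
\]
By a recent theorem of Odaka \cite{Od}, which completes his work with Namikawa \cite{NO}, the smooth locus of $X$ is a hyperk\"ahler cone. The group $\SU$ rotates its complex structures. We deform $\db$ by the real moment map of $\nu$, as in Witten's holomorphic Morse theory \cite{Wi}; the relation of that theory to local cohomology was studied by Wu \cite{Wu}. Local cohomology classes then acquire square integrable representatives, on which the raising operator is homotopic to $h_\nu$.

The main obstacle is that the hyperk\"ahler metric is incomplete. Its Laplacian commutes with $\SU$ formally, but the boundary conditions suited to $\db$ need not. A complete K\"ahler metric would remove the boundary, at the cost of the symmetry. We keep the symmetry and give up the K\"ahler condition instead. Averaging a complete K\"ahler potential over $\SU$ gives a complete invariant metric which is hyperk\"ahler with torsion, and Verbitsky's K\"ahler identities \cite{V1} hold for such metrics.

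We should say what is not done here. We construct neither a variety with cohomology $M_\gamma$ nor an analogue of the tilting module of \cite{MSY}. Our results depend on the preprint \cite{Od} through Theorem \ref{thm:odaka} below. It would be interesting to find a relative version of Theorem \ref{thm:intro1} when $X^T$ has positive dimension.

The paper is organized as follows. Section 2 provides the hyperk\"ahler structure and the action of $\SU$. Section 3 treats the algebra of $M$, and Section 4 the Hodge theory. Section 5 combines the two and ends with explicit formulae.

\section{Symplectic singularities and hyperk\"ahler cones}

We first recall the metric structure of a symplectic singularity, and then put it in the form that we need. Throughout, $c$ and $C$ denote positive constants which may change from line to line.

\subsection{The cone metric}

A normal variety has \emph{symplectic singularities} if its smooth locus carries a symplectic form $\Omega$ which extends to a regular $2$-form on a resolution. Such singularities are rational and Gorenstein \cite{Be}. We call $X=\Spec R$ \emph{conical} if $R$ is nonnegatively graded, $R^0=\C$, and $\Omega$ is homogeneous of positive degree. Until Proposition \ref{prop:su2} is proved we allow real degrees.

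Embed $X\subset\C^m$ by homogeneous generators $x_a$ of degrees $k_a>0$. Define $\|x\|$ by $\sum|x_a|^2\|x\|^{-2k_a}=1$ and $\|0\|=0$. Let $\Sigma$ be the union of the singular locus and the vertex, and let $X^\circ=X\setminus\Sigma$. Choose nonzero homogeneous generators $s_i$ of the ideal of $\Sigma$. The scale invariant function
\[ \lambda=\sum_i|s_i|^2\,\|x\|^{-2\deg s_i} \]
measures the distance to $\Sigma$.

\begin{definition}\label{def:cone}
A \emph{hyperk\"ahler cone structure} on $X$ is a hyperk\"ahler structure $(g,I,J,K)$ on $X^\circ$, with $I$ the given complex structure and $\Omega=g(J\cdot,\cdot)+ig(K\cdot,\cdot)$, such that:
\begin{enumerate}
\item $g=dr^2+r^2g_S$ is a cone over $S=\{r=1\}\subset X^\circ$, and $r\partial_r$ generates the grading;
\item $r^2$ extends to a plurisubharmonic function on $X$, and $c\|x\|\le r\le C\|x\|$;
\item $|d\lambda|_g\le C\lambda^{-C}$ on $S$.
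\end{enumerate}
\end{definition}

The volume form is a constant multiple of $\Omega^n\wedge\bar\Omega^n$, so $S$ has finite volume. The sets $S\cap\{\lambda\ge\epsilon\}$ are compact.

\begin{theorem}[\cite{Od}]\label{thm:odaka}
Every symplectic singularity is analytically isomorphic to the vertex of a conical symplectic singularity $X'$, with a form of degree $2$, which has the following property. Given any symplectic form of degree $2$ on $X'$ and any torus of graded automorphisms preserving it, there is a hyperk\"ahler cone structure with that form, invariant under the maximal compact subgroup of the torus.
\end{theorem}

We indicate where each part is found. The cone $X'$ is the K-polystable cone of \cite[Corollary 1.3]{Od}. It carries a Ricci-flat K\"ahler cone metric $g$ invariant under the compact torus \cite[Section 1, (H3)]{Od}, which is smooth on the smooth locus by \cite{Ng}. Condition 2 is \cite[Lemma 2.1]{Od}. Condition 3 follows from the polynomial lower bound on the transverse metric near the exceptional divisor of a resolution \cite[Section 2.3]{Od}. The form is parallel by \cite[Theorem 1.1]{Od}. To normalize it, write $\operatorname{Re}\Omega=g(A\cdot,\cdot)$ and replace $g$ by $g(|A|\cdot,\cdot)$. As $A$ is parallel, this is a uniformly equivalent cone metric with the same connection, and we take $J=A|A|^{-1}$.

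\subsection{Rotating the complex structures}

The vector fields $\xi_1,\xi_2,\xi_3$ obtained by applying $I,J,K$ to $r\partial_r$ are Killing fields. They are tangent to $S$ and rotate the complex structures. Since $\nabla(r\partial_r)$ is the identity, we have $[\xi_1,\xi_2]=-2\xi_3$ and its cyclic permutations. Thus
\[ H=-i\xi_1,\qquad E=\tfrac12(\xi_2+i\xi_3),\qquad F=-\bar E \]
is an $\mathfrak{sl}_2$-triple. The field $E$ has type $(0,1)$, so each $f\in R^k$ satisfies $Ef=0$ and $Hf=kf$.

The field $\xi_1$ is complete, but a trajectory of $\xi_2$ might run into $\Sigma$. This is excluded under additional hypotheses in \cite[Theorem 6.16]{NO}. We need the general case, so we include a proof.

\begin{proposition}\label{prop:su2}
For any hyperk\"ahler cone structure, the fields $\xi_a$ integrate to an action of $\SU$ on $X^\circ$, and the degrees of $R$ are integers.
\end{proposition}

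\begin{proof}
The fields $\xi_a$ foliate $S$. Modulo $\xi_1$, each leaf is locally a round sphere of radius $1/2$, with Laplacian $\Box=\xi_2^2+\xi_3^2$. For a constant $b\geq0$, consider the $\xi_1$-invariant, upper semicontinuous, locally integrable functions $u$ on $S$ with $\Box u\ge-b$ along the leaves. This class is closed under maxima, and $\Box u+b$ is a positive measure on $S$. Since the $\xi_a$ preserve volume,
\begin{equation}\label{eq:mass}
\int_S(\Box u+b)=b\vol(S)\quad\text{if $u$ is constant outside a compact set.}
\end{equation}

\emph{Step 1: no mass is lost at $\Sigma$.} Let $k=\deg s_1$. If $u$ is plurisubharmonic on $X^\circ$ and $r\partial_ru=k$, then
\[ \Box u+2k=\Hess u(\xi_2,\xi_2)+\Hess u(I\xi_2,I\xi_2), \]
which lies between $0$ and $r^2\operatorname{tr}_g\Hess u$. Apply this to
\[ u_l=\max(\log|s_1|,\ k\log r-l). \]
By \eqref{eq:mass}, the measures $m_l=\Box u_l+2k$ on $S$ have mass $2k\vol(S)$. They converge weakly to $m_\infty=\Box\log|s_1|+2k$.

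Let $\omega=dd^cr^2$. By homogeneity, $m_l(\{\lambda\le\epsilon\})$ is at most a constant times the mass of $dd^cu_l\wedge\omega^{2n-1}$ on the compact set $\{\lambda\le\epsilon,\ c\le\|x\|\le C\}\subset X$. The potential $r^2$ is locally bounded. By Bedford--Taylor theory on complex spaces \cite{De85}, \cite[Chapter III]{De}, these measures converge to a multiple of $[s_1=0]\wedge\omega^{2n-1}$, which gives no mass to nowhere dense analytic subsets of the hypersurface $\{s_1=0\}$. The set $\Sigma$ is such a subset, as it has codimension at least two in $X$. Hence $\limsup_l m_l(\{\lambda\le\epsilon\})$ tends to zero with $\epsilon$, and $m_\infty(S)=2k\vol(S)$.

\emph{Step 2: almost every leaf is complete.} Let $\rho(x)$ be the least lifetime of the trajectories of $\cos\theta\,\xi_2+\sin\theta\,\xi_3$ starting at $x\in S$, truncated above at $\pi/4$. It is positive, lower semicontinuous and $\xi_1$-invariant. Equivalently, $\rho(x)$ is the largest radius $\le\pi/4$ of a disc in the sphere over which the local parametrization of the leaf at $x$ can be continued. In particular $\rho$ is Lipschitz along leaves. On a trajectory of finite lifetime $\lambda$ tends to zero, so condition 3 gives $\rho\ge c\lambda^{C}$.

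Put $u=-\log\sin\rho$. Suppose $\rho(x)<\pi/4$, and let $y_0$ be the point of the sphere at which a shortest trajectory ends. For $y$ near $x$ in the leaf we have $\rho(y)\le\operatorname{dist}(y,y_0)$, with equality at $x$. Indeed, the continuations over the discs about $x$ and $y$ agree on their convex intersection, so if the second disc contained $y_0$ the trajectory could be prolonged. The function $-\log\sin\operatorname{dist}(\cdot,y_0)$ has Laplacian $2$. Therefore $u$ satisfies a strict sub-mean value inequality at $x$. Where $\rho=\pi/4$, it takes its least possible value. So $u$ is subharmonic on leaves, and is not harmonic near any point with $\rho<\pi/4$.

For large $N$ the function $u+N\log|s_1|$ tends to $-\infty$ as $\lambda\to0$. Apply \eqref{eq:mass} to its maximum with $-l$, and let $l\to\infty$. We find that $\Box u+Nm_\infty$ has mass at most $2Nk\vol(S)$. By Step 1, $\Box u=0$, so the set $\{\rho<\pi/4\}$ has measure zero. This set is open in each leaf. Its saturation is thus a countable union of its images under local flows, and also has measure zero. On the remaining leaves the $\xi_a$ are complete. Hence $\SU$ acts on a subset $U\subset X^\circ$ of full measure.

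\emph{Step 3: every leaf is complete.} On an orbit in $U$, a function $f\in R^k$ is zero or a highest weight vector of weight $k$. So if $f\neq0$, then $k$ is an integer and $F^{k+1}f=0$ on $U$, hence on $X^\circ$. Thus $R$ lies in the algebra of $\mathfrak{su}(2)$-finite smooth functions, on which $\SU$ acts by algebra automorphisms. For $\zeta\in\SU$, define a smooth map $\Phi_\zeta:X^\circ\to X$ by $f\circ\Phi_\zeta=\zeta f$ for $f\in R$. On $U$ it is the action of $\zeta$. Applying $\zeta$ to the identity $df\circ I=i\,df$ between finite vectors shows that $\Phi_\zeta$ is holomorphic for the rotated complex structure on its source.

The plurisubharmonic functions $r^2\circ\Phi_\zeta$ and $r^2$ agree on $U$, and therefore everywhere. Since $r^2$ is strictly plurisubharmonic on the source, the fibres of $\Phi_\zeta$ are discrete. So $\Phi_\zeta$ is locally a branched covering of the normal space $X$. It has local degree one, being injective on a set of full measure. It is therefore a local isomorphism, and its image lies in $X^\circ$. The maps $\Phi_\zeta$ give the action.
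\end{proof}

The proof shows that $f\in R^k$ generates a finite dimensional representation of $\SU$, all of whose elements are $O(r^k)$. The Weyl element $w=\exp\frac\pi2(E-F)$ reverses $I$. So
\[ \sigma f=\overline{wf} \]
is again holomorphic and homogeneous, and $\sigma$ is an antilinear graded automorphism of $R$. If a compact torus preserves the cone structure, then it commutes with $\SU$, and $\sigma$ reverses its weights.

\subsection{Normalizing the grading}

We now transfer this structure to an arbitrary conical symplectic singularity.

\begin{proposition}\label{prop:normalize}
Let $X$, $\Omega$ and $T$ be as in the introduction, with any conical grading. Among the gradings obtained by rescaling it and adding a rational cocharacter of $T$, exactly one has $\deg\Omega=2$ and $\dim R^k_\gamma=\dim R^k_{-\gamma}$. For this grading, $X$ has a hyperk\"ahler cone structure invariant under the maximal compact subgroup of $T$.
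\end{proposition}

\begin{proof}
Let $\mathbb T$ be generated by $T$ and the given dilations. The completed local ring of $X$ at $0$ is that of the cone $X'$ of Theorem \ref{thm:odaka}. Its automorphism group is an extension of a linear algebraic group by a pro-unipotent group, so its maximal tori are conjugate (compare \cite{HM}). We may thus assume that $\mathbb T$ commutes with the dilations of $X'$. Both actions have finite dimensional weight spaces, so they have the same finite vectors, and $X=X'$. From now on `degree' refers to the grading of $X'$.

A nonzero homogeneous holomorphic $2$-form on $X^\circ$ has degree $l\ge2$. Indeed, an orbit of $\R_{>0}\times\SU$ is a holomorphically immersed copy of $\C^2\setminus0$. The tangent bundle of $X^\circ$ is flat along it, since the curvature is annihilated by $r\partial_r$ and the $\xi_a$. In a parallel frame the coefficients of the form are holomorphic functions on $\C^2\setminus 0$ of degree $l-2$, and Hartogs' theorem applies.

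Accordingly, write $\Omega=\Omega_2+\Omega_3+\cdots$. The canonical module has a generator of degree $2n$, and the units of $R$ are constant. So $\Omega^n=\Omega_2^n$, and $\Omega_2$ is symplectic. Let $\Omega_l$ be the next nonzero term, and let $Z$ be the holomorphic Euler field. Define a vector field $Y$ by $\iota_Y\Omega_2=l^{-1}\iota_Z\Omega_l$. It is $\mathbb T$-invariant and raises degrees, so it is a locally nilpotent derivation of $R$. The automorphism $\exp(-Y)$ removes $\Omega_l$ and otherwise changes only higher terms. The $2$-forms of a fixed $\mathbb T$-weight form a finite dimensional space, so after finitely many steps $\Omega$ has degree $2$.

Theorem \ref{thm:odaka} now gives the invariant structure, and $\sigma$ gives the symmetry of dimensions. After rescaling, the old and new gradings differ by a rational cocharacter which preserves $\Omega$ and commutes with $\mathbb T$. It lies in $T$ by maximality. For uniqueness, compare the lowest degrees of $R_\gamma$ and $R_{-\gamma}$.
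\end{proof}

We fix this grading and this structure for the rest of the paper, and take the $x_a$ to be $T$-weight vectors. Let $Z_\nu$ be the holomorphic vector field of $\nu\in\mathfrak t$. The moment map is $h_\nu=\frac12\Omega(Z_\nu,Z)$.

\section{Local cohomology along the attracting set}

In this section we establish the algebraic properties of $M$, and describe its classes by differential forms. We assume from now on that $X^T=\{0\}$.

\subsection{Finiteness and duality}

Suppose $\nu$ fixes only the vertex. A point lies in $X^+$ if and only if its nonzero coordinates have positive $\nu$-weight. It is equivalent to ask that they have nonnegative weight, since the limit then exists and is fixed. Hence $X^+$ depends only on the chamber $\fc$ of $\nu$.

Fix an integral $\nu_0\in\fc$. Let $f=(f_1,\dots,f_p)$ be the coordinates of negative $\nu_0$-weight; they cut out $X^+$. The functions $\sigma f_i$ cut out the attracting set $X^-$ of $-\fc$, and $X^+\cap X^-=\{0\}$. A subscript $(d)$ will denote the part of $\nu_0$-weight $d$.

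\begin{lemma}\label{lem:finite}
We have $H^i_{X^+}(X,\cO_X)=0$ for $i\ne n$. Each $M_{(d)}$ is finite dimensional, and it vanishes for $d\ll0$.
\end{lemma}

\begin{proof}
We first recall why $\dim X^\pm\le n$. On an equivariant projective resolution, the fixed locus of $\nu_0$ is smooth and projective. The extension of $\Omega$ restricts to zero on it, because the dilations act trivially on holomorphic forms of a projective manifold. On an attracting cell an invariant form is pulled back from the fixed locus, so it vanishes there too. Thus $X^\pm$ meets the smooth locus in an isotropic subset. The same argument applies to the other symplectic leaves, which are finite in number and whose normalized closures have symplectic singularities \cite{Kal}.

Since $X$ is Cohen--Macaulay, the vanishing for $i<n$ follows. The quotient of $X\setminus X^+$ by $\nu_0(\C^\times)$ is $\Proj\bigoplus_{d\ge0}R_{(-d)}$, which is projective over $\Spec R_{(0)}$. This morphism is an isomorphism away from the vertex, and its fibre over the vertex is $(X^-\setminus0)/\C^\times$, of dimension at most $n-1$. So $H^i(X\setminus X^+,\cO)=0$ for $i\ge n$, which gives the remaining vanishing. Coherence of direct images shows that $M_{(d)}$ is a finitely generated $R_{(0)}$-module, and it is supported at the vertex. The last claim is Serre's theorem on large twists.
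\end{proof}

Let $M'=H^n_{X^-}(X,\cO_X)$, so that $\sigma$ gives an antilinear isomorphism $M\to M'$. Since $\Omega^n$ generates the canonical module, $H^{2n}_0(X,\cO_X)$ is the graded dual of $R$. Its top part is a line of degree $-2n$ and weight $0$. Let $\Res$ be the projection to this line, identified with $\C$; we will fix the scalar later. For a sequence $t$ of elements of $R$, write
\[ \check C(t)=\bigotimes_i\big(R\to R[t_i^{-1}]\big) \]
for the complex computing local cohomology along its zero set.

\begin{lemma}\label{lem:duality}
The sesquilinear form $\Res(a\cup\sigma b)$ pairs $M^k_\gamma$ perfectly with $M_\gamma^{-k}$.
\end{lemma}

\begin{proof}
We work with modules graded by weight and degree. Put $\check C^+=\check C(f)\simeq M[-n]$ and $\check C^-=\check C(\sigma f)\simeq M'[-n]$. Consider
\[ \check C^+\longrightarrow\RHom(\check C^-,\check C^+\otimes \check C^-)\longrightarrow\RHom(\check C^-,\check C^+). \]
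The cone of $\check C^+\otimes\check C^-\to\check C^+$ is built from modules on which some $\sigma f_i$ is invertible, and $\RHom(\check C^-,-)$ kills these. So the second map is an isomorphism.

Let $t$ be a nonempty product of the $\sigma f_i$, of weight $\beta$. In weight $\gamma$, the complex $\RHom(R[t^{-1}],M)$ is the derived limit of the tower $(M_{\gamma-l\beta})_{l\ge0}$. This tower is eventually zero by Lemma \ref{lem:finite}. So the composite is an isomorphism, and hence so is the first map. As $\check C^+\otimes\check C^-\simeq H_0^{2n}(X,\cO_X)[-2n]$, the cup product identifies $M$ with the graded dual of $M'$.
\end{proof}

\subsection{Dolbeault representatives}

We pass from \v Cech cochains to forms by means of cutoff functions, as in the theory of residue currents \cite{Pa}. Let $t=(t_1,\dots,t_p)$ be any sequence of homogeneous polynomials. Choose smooth functions $\chi_i$ on $\C^m$, equal to $1$ near $\{t_i=0\}$. For $P\subset\{1,\dots,p\}$ and $u\in R[t_i^{-1}:i\in P]$, put
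\[
\Theta(u)=u\,\theta_1\wedge\dots\wedge\theta_p,\qquad
\theta_i=\begin{cases}\db\chi_i&i\in P,\\ \chi_i&i\notin P.\end{cases}
\]
This is an $R$-linear chain map from $\check C(t)$ to the $(0,\bullet)$-forms on $X^\circ$. Its values are restrictions of smooth forms on $\C^m$, supported in $\bigcap_i\operatorname{supp}\chi_i$. Under concatenation of sequences, cup products go to wedge products.

\begin{lemma}\label{lem:residue}
Suppose that $t$ cuts out the vertex and that $X\cap\bigcap_i\operatorname{supp}\chi_i$ is compact. Then $u\mapsto\int_{X^\circ}\Theta(u)\wedge\Omega^n$ induces a nonzero multiple of $\Res$ on $H_0^{2n}(X,\cO_X)$, which is independent of $t$ and the $\chi_i$.
\end{lemma}

\begin{proof}
Our forms pull back to smooth forms on a resolution, so Stokes' theorem shows that the functional is defined on cohomology. Replacing $\chi_i$ by $\chi_i'$ changes $\Theta$ by a homotopy, given on the $i$th factor by multiplication by $\chi_i-\chi_i'$. Given two sequences with cutoffs, concatenate them. Replacing all the cutoffs of either one by $1$ is a compactly supported homotopy, and yields the functional of the other. This proves independence.

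The functional is therefore invariant under the circle of dilations, so it is a multiple of $\Res$. Now let $t$ be a homogeneous system of parameters, and write $dt_1\wedge\dots\wedge dt_{2n}=b\,\Omega^n$ with $b\in R$. Take $\chi_i$ to be a compactly supported function of $t_i$. By Cauchy's formula, the value on $b/(t_1\cdots t_{2n})$ is $\pm(2\pi i)^{2n}$ times the degree of $t:X\to\C^{2n}$.
\end{proof}

\section{Hodge theory on the smooth locus}

We now construct a space of harmonic forms on $X^\circ$ which is a unitary representation of $\SU$. The formal identities below are due in substance to Verbitsky \cite{V1,V2}, and the notion of positivity is that of \cite{AV}. We give the short derivations, since we need a twisted and equivariant version.

\subsection{The quaternionic Dolbeault complex}

The complexified cotangent bundle of $X^\circ$ factors as $W\otimes\cE$, where $W=\C^2$ is trivial and carries the action of $I,J,K$. Both factors have a parallel antilinear map $j$ with $j^2=-1$, and $j\otimes j$ is complex conjugation. The action of $\SU$ is the product of the standard representation on $W$ and an action on $\cE$ preserving $j$ and the connection.

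Let $A^q$ be the space of smooth sections of $\Lambda^q\cE$. For $v\in W^*$, define $d_v:A^q\to A^{q+1}$ by taking the covariant derivative, contracting with $v$, and antisymmetrizing. If $v\ne0$, contraction with $v$ identifies $\cE$ with the $(0,1)$-forms of one of the complex structures, and $d_v$ with its $\db$-operator. Thus $d_v$ is linear in $v$, and
\[ d_v^2=0,\qquad j\,d_v=d_{jv}\,j,\qquad \zeta\, d_v\,\zeta^{-1}=d_{\zeta v}\quad(\zeta\in\SU). \]

The antilinear involution $jw$ of $W^*$ preserves the line belonging to $I$. Choose a unit vector $v_0$ on this line fixed by $jw$, and use it to identify $(A^\bullet,d_{v_0})$ with the Dolbeault complex of $I$. Then $\sigma=jw$ is an antilinear automorphism of the algebra $A^\bullet$. It commutes with $\db$ and extends our earlier $\sigma$.

\begin{lemma}\label{lem:cartan}
On $A^\bullet$ we have $E=\db\,\iota_E+\iota_E\,\db$ and $[H,\db]=\db$.
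\end{lemma}

\begin{proof}
The operator $[E,\db]=d_{Ev_0}$ kills local holomorphic functions, so $Ev_0$ is a multiple of $v_0$. As $E$ is nilpotent on $W^*$, we get $Ev_0=0$ and $Hv_0=v_0$. This proves the second formula. The two sides of the first are derivations which commute with $\db$ and agree on functions.
\end{proof}

The $j$-invariant elements of $A^2$ correspond to real symmetric forms on the tangent bundle which are invariant under $I,J,K$. For a real function $u$ and a unit vector $v$, put $\eta_u=d_vd_{jv}u$. This is $j$-invariant and independent of $v$. We normalize the correspondence so that $\eta_u$ goes to
\[ \Hess_{\mathbb H}u=\tfrac14(1+I^*+J^*+K^*)\Hess u , \]
and order such elements of $A^2$ by the corresponding symmetric forms. If $u$ is plurisubharmonic, then $\Hess_{\mathbb H}u$ is at least half of its Levi form $\frac12(1+I^*)\Hess u$.

The element $\eta_0=\eta_{r^2/2}$ corresponds to $g$ and is parallel. We define $\int u\,\eta_0^n=\int u\,d\vol_g$. On $(0,2n)$-forms this is a constant multiple of integration against $\Omega^n$. Stokes' formula $\int d_v\alpha=0$ holds for every $v$ and compactly supported $\alpha$. By simultaneous diagonalization, $\eta'\ge\eta\ge0$ implies $\eta'^n\ge\eta^n\ge0$.

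\subsection{A complete invariant metric}

We say that a quantity is \emph{tempered} if it is $O((1+r)^C)$ on all of $X^\circ$. In particular, it stays bounded as one approaches a point of $\Sigma$.

\begin{proposition}\label{prop:metric}
There is a smooth $\SU$-invariant function $\kappa$ on $X^\circ$ with the following properties, where $\eta=\eta_\kappa$.
\begin{enumerate}
\item $\Hess_{\mathbb H}\kappa$ is a complete Riemannian metric.
\item In this metric, $|dx_a|$ and $|d\kappa|$ are tempered.
\item $\int_{r\le t}\eta^n\le C(1+t)^C$.
\end{enumerate}
\end{proposition}

\begin{proof}
We start from Grauert's complete metric \cite{Gra}. Let $\psi=\log\sum|s_i|^2$. Choose a smooth, positive, increasing, convex function $\beta(t)$ on $\R$ which equals $1/\log(-t)$ for $t\ll0$ and is linear for $t\gg0$. Put
\[ \kappa_0=\sum_a|x_a|^2+\beta(\psi),\qquad \kappa_1=\int_{\SU}\zeta\kappa_0\,d\zeta,\qquad \kappa=\kappa_1+\kappa_1^2 . \]
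These functions are positive and tempered. The Levi form $g_0$ of $\kappa_0$ dominates a multiple of $\sum|dx_a|^2+\beta''(\psi)\,d\psi^2$. It is complete, because $\sqrt{\beta''(t)}\ge1/(|t|\log|t|)$ for $t\ll0$. We have
\[ \Hess_{\mathbb H}\kappa\ \ge\ \Hess_{\mathbb H}\kappa_1+\tfrac12d\kappa_1^2\ \ge\ \tfrac12\int\zeta^*g_0\,d\zeta+\tfrac12d\kappa_1^2 . \]
A path which leaves every compact set has infinite length for each $\zeta^*g_0$. By the Cauchy--Schwarz inequality it has infinite length for their average, which proves 1. The functions $\zeta x_a$ span a finite dimensional space, so $|dx_a|^2\le C\int|d(\zeta x_a)|^2d\zeta$ as quadratic forms. Thus $|dx_a|$ and $|d\kappa_1|$ are bounded, which proves 2.

For 3, take $t\ge1$ and a compact set $Q\subset X^\circ\cap\{r\le t\}$. Let $b=1+\sup_{r\le2t}\kappa$, and subtract a constant from $\psi$ to make it negative on $\{r\le 2t\}$. On $\{r<2t\}$ compare the functions
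\[ u_1=\kappa+\delta\psi+2b,\qquad u_2=b\,r^2/t^2 . \]
For small $\delta>0$ we have $u_1>u_2$ on $Q$. We have $u_1<u_2$ near $\Sigma$ and where $r^2\geq3t^2$. So a regularized maximum $u$ equals $u_1$ near $Q$, and equals $u_2$ outside a compact subset of $X^\circ\cap\{r<2t\}$. It is a convex nondecreasing function of $u_1$ and $u_2$, so $\eta_u\ge0$. Also $\eta_u\ge\eta$ on $Q$. By Stokes' formula,
\[ \int_Q\eta^n\le\int_{r<2t}\eta_u^n=\int_{r<2t}\eta_{u_2}^n=C\,b^nt^{2n}. \]
The right-hand side is independent of $Q$ and grows polynomially in $t$.
\end{proof}

Locally $\eta=\sum_{i=1}^n e_i\wedge je_i$. We give $\Lambda^\bullet\cE$ the Hermitian metric for which the $e_i,je_i$ are orthonormal, and define $L^2$ using the measure $\eta^n/n!$. Let $L$ be multiplication by $\eta$, with adjoint $\Lambda$. Let $*$ be the complex linear symplectic star operator of $\eta$. Then $*^2=1$, and
\[ (\alpha,\alpha')=\int\alpha\wedge *j\alpha' . \]
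On the primitive forms of degree $n$, namely those killed by $L$, the operator $*$ is a sign depending only on $n$. The group $\SU$ acts unitarily.

\subsection{Twisting by the moment map}

Fix $\nu\in\fc$ and write $h=h_\nu$. Let $V$ be the vector field generating $e^{it\nu}$. It preserves the hyperk\"ahler cone structure, so it commutes with $\SU$. The flow $e^{t\nu}$ is generated by $-IV$. Put
\[ \mu(x)=\tfrac14\,\tfrac{d}{dt}\big|_{t=0}\,r^2(e^{t\nu}x)=\tfrac12\,g(\xi_1,V). \]
Since $\nabla V$ is skew and $\nabla_{\xi_1}V=\nabla_V\xi_1=IV$, we find $d\mu=g(I\cdot,V)$. Writing $V^\flat=g(V,\cdot)$, we deduce
\begin{equation}\label{eq:mu}
(\db-\partial)\mu=-iV^\flat,\qquad H\mu=0,\qquad E\mu=-h,\qquad \sigma\mu=-\mu .
\end{equation}
The functions $g(\xi_a,V)$ span the representation generated by $h$, so $|\mu|\le Cr^2$.

Let $V_v\in A^1$ be the contraction of $V^\flat$ with $v$, and define $D_v=d_v-iV_v\wedge$. Then
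\[ D:=D_{v_0}=e^{-\mu}\,\db\,e^{\mu}. \]
The form $V^\flat$ is $\SU$-invariant, although $\mu$ is not. Hence $\zeta D_v\zeta^{-1}=D_{\zeta v}$. It follows that $D_v^2=0$ for all $v$, so that any two of these operators anticommute. They commute with $L$.

\begin{lemma}\label{lem:kahler}
The Laplacian $\Delta=DD^*+D^*D$ commutes with $\SU$, $L$ and $\Lambda$.
\end{lemma}

\begin{proof}
Let $D'_v=d_v+iV_v\wedge$. Since $V^\flat$ is real, $D'_v\,j=-j\,D_{jv}$. Integration by parts against $D_v$ produces $D'_v$, so the formal adjoint on $A^q$ is $D_v^*=(-1)^{q+1}*D_{jv}*$. Weil's formula expresses $*$, up to signs depending on the degree, as the Weyl element of the $\mathfrak{sl}_2$ generated by $L$ and $\Lambda$. As $D_{jv}$ has degree one and commutes with $L$, we obtain the usual identity
\[ D_v^*=\pm[\Lambda,D_{jv}], \]
with a sign independent of $q$ and $v$.

The bilinear expression $\{D_v,[\Lambda,D_{v'}]\}$ is skew in $v$ and $v'$, since $\{D_v,D_{v'}\}=0$. So it is $\det(v,v')$ times a fixed operator. Hence $\{D_v,D_v^*\}$ is the same for all unit vectors $v$, and it commutes with $\SU$. Finally $[L,D^*]=\pm D_{jv_0}$ anticommutes with $D$. So $\Delta$ commutes with $L$, and with its adjoint.
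\end{proof}

Let $\cH$ be the space of $L^2$ forms killed by $\Delta$, and let $\Pi$ be the orthogonal projection onto it. By Lemma \ref{lem:kahler}, $\Pi$ commutes with $\SU$ and with the bounded operator $L$.

By completeness there are compactly supported functions $0\le\vartheta_l\le1$ tending to $1$, with $\sup|d\vartheta_l|\to0$. After averaging, they are $\SU$-invariant. The standard cutoff argument \cite[Chapter VIII]{De}, which does not depend on the choice of smooth measure, shows that $\cH=L^2\cap\ker D\cap\ker D^*$. For a smooth $L^2$ form $\phi$, it has two further consequences.
\begin{itemize}
\item[(H1)] If $D\phi$ is $L^2$, then $\Pi D\phi=0$.
\item[(H2)] If $D\phi=0$, then $\phi-\Pi\phi$ is an $L^2$-limit of forms $D\alpha$ with $\alpha$ compactly supported.
\end{itemize}
We will not need $D$ to have closed range.

\section{The Lefschetz theorem}

It remains to embed $M$ in $\cH$, and to read off the consequences.

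\subsection{Local cohomology classes as harmonic forms}

Let $N$ be a common multiple of the $k_a$, and put $q=1+\sum_a|x_a|^{2N/k_a}$. Both $q$ and $\sigma q$ are comparable to $1+r^{2N}$. Choose a smooth function $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. We define $\Theta$ on $\check C(f)$ using the cutoffs
\[ \chi_i=\chi\big(\epsilon^{-1}|f_i|^2\,q^{-\deg f_i/N}\big), \]
which satisfy $H\chi_i=0$. Outside a bounded set, their common support lies in any prescribed conical neighbourhood of $X^+\setminus0$ once $\epsilon$ is small. In particular, we may assume that the $\chi_i$ and $\sigma\chi_i$ together have compact common support on $X$.

\begin{lemma}\label{lem:decay}
Let $\epsilon$ be sufficiently small. For any cochain $u\in\check C(f)$, the form $\phi=e^{-\mu}\Theta(u)$ satisfies $|\phi|+|\iota_E\phi|\le Ce^{-cr^2}$. These two forms, and their products with tempered forms, are $L^2$.
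\end{lemma}

\begin{proof}
The coordinates which are not identically zero on $X^+$ have positive $\nu$-weight. So $e^{-t\nu}$ contracts $X^+\cap\{\|x\|=1\}$ uniformly as $t\to\infty$. Since $\|x\|$ is continuous and comparable to $r$, there is a $t>0$ such that $r(e^{-t\nu}x)\le r(x)/2$ on a conical neighbourhood of $X^+\setminus0$. The function $t\mapsto r^2(e^{t\nu}x)$ has second derivative $4|V|^2$, so it is convex. Thus $4t\mu\ge\frac34r^2$ on this neighbourhood. As $\mu$ is bounded on bounded sets, we have $\mu\ge cr^2-C$ on the support of $\Theta(u)$.

We have $|f_i|^2\ge\epsilon$ on the support of $\db\chi_i$. So $\Theta(u)$ is a combination of products of the $\db\bar x_a$ with tempered coefficients. These forms are tempered by Proposition \ref{prop:metric}, and so are the functions $\iota_E\db\bar x_a=-\overline{Fx_a}$. This gives the pointwise bound. Square integrability follows from part 3 of Proposition \ref{prop:metric}.
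\end{proof}

\begin{definition}
Represent $a\in M$ by a cocycle $u$, and put $\phi_a=e^{-\mu}\Theta(u)$. This is a $D$-closed element of $A^n$. Define
\[ \Psi a=\Pi\phi_a\in\cH . \]
By (H1) it does not depend on the cocycle.
\end{definition}

\begin{proposition}\label{prop:psi}
The map $\Psi$ has the following properties.
\begin{enumerate}
\item If $a\in M^k_\gamma$, then $\Psi a$ is $\SU$-finite, $H\Psi a=k\Psi a$, and $E\Psi a=\Psi(ha)$.
\item For a normalization of $\Res$ independent of $\nu$, we have
\[ \Res(a\cup\sigma b)=(\Psi a,w\Psi b). \]
\end{enumerate}
\end{proposition}

\begin{proof}
Represent $a\in M^k_\gamma$ by a cocycle of degree $k-n$. Each term of $\phi_a$ contains $n$ factors $\db\chi_i$, of $H$-weight one by Lemma \ref{lem:cartan}. So $H\phi_a=k\phi_a$. The same lemma and \eqref{eq:mu} give
\begin{equation}\label{eq:homotopy}
E\phi_a=h\phi_a+D(\iota_E\phi_a).
\end{equation}
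Let $\alpha\in\cH$ be $\SU$-finite. Since $\vartheta_l$ is invariant and $D^*\alpha=0$, Equation \eqref{eq:homotopy} yields
\[ (\vartheta_l\phi_a,F\alpha)=(\vartheta_lE\phi_a,\alpha)=(\vartheta_lh\phi_a,\alpha)-(\db\vartheta_l\wedge\iota_E\phi_a,\alpha). \]
The last term tends to zero by Lemma \ref{lem:decay}, and $h\phi_a=\phi_{ha}$. We conclude that $(\Psi a,F\alpha)=(\Psi(ha),\alpha)$. So $E\Psi a=\Psi(ha)$ holds in each isotypic component of $\cH$. As $M_\gamma$ is finite dimensional and graded, $h^la=0$ for some $l$. But $E^l$ is injective on vectors of weight $k$ in any irreducible representation of highest weight at least $k+2l$. Hence $\Psi a$ has finitely many nonzero components. This proves 1.

The factors $e^{-\mu}$ and $\sigma e^{-\mu}$ cancel. So $\phi_a\wedge\sigma\phi_b$ is the representative of $a\cup\sigma b$ attached to the cutoffs $\chi_i,\sigma\chi_i$. By Lemma \ref{lem:residue}, its integral is a fixed nonzero multiple of $\Res(a\cup\sigma b)$.

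The pairing $\int\phi\wedge\sigma\phi'$ is continuous on $L^2$. Since $\sigma D=e^{\mu}\db e^{-\mu}\sigma$, Stokes' formula shows that it vanishes when one argument is $D$-closed and the other is $D$ of a compactly supported form. By (H2),
\[ \int\phi_a\wedge\sigma\phi_b=\int\Psi a\wedge j\,w\Psi b . \]
To finish we use a device of Gromov \cite{Gro}. We have $L\phi_b=D(d_{jv_0}\kappa\wedge\phi_b)$, and $d_{jv_0}\kappa$ is tempered. By (H1), $L\Psi b=\Pi L\phi_b=0$. So $jw\Psi b$ is primitive, and the last integral is $(\Psi a,w\Psi b)$ up to a sign depending only on $n$.
\end{proof}

With this normalization, define
\[ B(a,b)=(-1)^{k(k-1)/2}\Res(a\cup\sigma b),\qquad a\in M_\gamma^k,\ b\in M_\gamma . \]
This form does not depend on $\nu\in\fc$.

\begin{theorem}\label{thm:main}
The form $B$ on the finite dimensional space $M_\gamma$ is Hermitian, and pairs $M^k_\gamma$ perfectly with $M^{-k}_\gamma$. For $\nu\in\fc$ and $k\ge0$:
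\begin{enumerate}
\item $h_\nu$ is self-adjoint for $B$;
\item $h_\nu^k:M_\gamma^{-k}\to M_\gamma^k$ is an isomorphism;
\item $(-1)^{k(k-1)/2}B(h_\nu^ka,a)>0$ for nonzero $a\in M_\gamma^{-k}$ with $h_\nu^{k+1}a=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
The pairing is perfect by Lemma \ref{lem:duality}. By part 2 of Proposition \ref{prop:psi}, $\Psi$ is therefore injective.

In a unitary representation of $\SU$, we have $E^*w=-wE$, and $w^*=(-1)^kw$ on vectors of weight $\pm k$. The sign $(-1)^{k(k-1)/2}$ is reversed by $k\mapsto k+2$ and is multiplied by $(-1)^k$ under $k\mapsto-k$. So $h$ is self-adjoint and $B$ is Hermitian.

The operator $E^k$ is injective on $\SU$-finite vectors of weight $-k$. Hence $h^k$ is injective on $M^{-k}_\gamma$, which has the same dimension as $M^k_\gamma$. This proves 2.

If $a$ is as in 3, then $\Psi a$ has weight $-k$ and is killed by $E^{k+1}$. It is thus a lowest weight vector, and $w\Psi a=E^k\Psi a/k!$. Consequently
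\[ (-1)^{k(k-1)/2}B(h^ka,a)=(E^k\Psi a,w\Psi a)=k!\,(\Psi a,\Psi a)>0 .\qedhere \]
\end{proof}

\subsection{Hilbert series and explicit formulae}

The function $\Upsilon$ of \eqref{eq:upsilon} has a denominator which is a product of factors $1-z^\gamma\tau^k$. To expand it in the direction of $\fc$, choose a generic $\nu_0\in\fc$ and regard $z^\gamma$ as small when $\langle\gamma,\nu_0\rangle>0$. A priori, the coefficients $\Upsilon_\gamma$ are rational functions of $\tau$.

\begin{theorem}\label{thm:series}
We have
\[ \Upsilon_\gamma(\tau)=\sum_k\dim M_\gamma^k\,\tau^k=\sum_{k\ge0}\dim\big(M_\gamma^{-k}\cap\ker h_\nu^{k+1}\big)\,[k+1]. \]
\end{theorem}

\begin{proof}
The local cohomology of the polynomial ring $\C[x_1,\dots,x_m]$ along $f_1=\dots=f_p=0$ lies in cohomological degree $p$. It has a basis of monomials with negative exponents in the $f_i$ and nonnegative exponents in the other variables. Its Euler characteristic is therefore the expansion of the Hilbert series in the direction of $\fc$. The same then holds for $R$, by a finite graded free resolution over this ring. By Lemma \ref{lem:finite}, the Euler characteristic for $R$ is $(-1)^n$ times the character of $M$. This gives the first equality. The second is the Lefschetz decomposition.
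\end{proof}

Suppose $X$ has a projective symplectic resolution with finitely many $T$-fixed points $y$. The form $\Omega$ groups the cotangent weights at $y$ into pairs
\[ z^{\gamma_{y,i}}\tau^{1+a_{y,i}},\qquad z^{-\gamma_{y,i}}\tau^{1-a_{y,i}}\qquad(1\le i\le n), \]
where $\langle\gamma_{y,i},\nu_0\rangle>0$.

\begin{corollary}\label{cor:fixed}
In this situation
\[ \Upsilon=\sum_y\ \prod_{i=1}^n\ \sum_{d\ge1}\,[d]\,\big(z^{\gamma_{y,i}}\tau^{a_{y,i}}\big)^d , \]
and the coefficient of each $z^\gamma$ in this sum is a character of $\SU$.
\end{corollary}

\begin{proof}
The structure sheaf of the resolution has no higher cohomology, so the Hilbert series is given by localization. With $u=z^{\gamma_{y,i}}\tau^{a_{y,i}}$, each pair of weights contributes
\[ \frac{-\tau}{(1-u\tau)(1-u^{-1}\tau)}=\frac{u}{(1-u\tau)(1-u\tau^{-1})}=\sum_{d\ge1}[d]\,u^d . \]
Now apply Theorem \ref{thm:series}.
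\end{proof}

The individual terms are not centred at $\tau^0$. The corollary is thus an infinite family of constraints linking the weights at different fixed points.

\begin{example}
Let $X=\{xy=h^l\}$, with $x,y$ of weights $\pm1$. Then $M=R[y^{-1}]/R$, and for $d\ge1$
\[ M_d=\C[h]/(h^{ld})\cdot y^{-d}\cong H^\bullet(\mathbb P^{ld-1}),\qquad \Upsilon=\sum_{d\ge1}[ld]\,z^d . \]
The space $\mathbb P^{ld-1}$ parametrizes twisted quasimaps of degree $d$ to $T^*\mathbb P^{l-1}$. The case $l=3$ is the first example of \cite{MSY}. For a general hypertoric variety, the quasimap space of degree $\gamma$ in \cite{MSY} is toric. Corollary \ref{cor:fixed} gives its Bia\l ynicki-Birula decomposition, with a fixed component $\prod_i\mathbb P^{d_i-1}$ for each expression $\gamma=\sum_id_i\gamma_{y,i}$ with all $d_i\geq1$.
\end{example}

\begin{example}
Let $X$ be the nilpotent cone of a semisimple Lie algebra. The $f_i$ are the $n$ root coordinates of negative weight, and they form a regular sequence. The lowest weight of $M$ is the sum of the positive roots. The corresponding weight space is the coinvariant algebra of the Weyl group, times $(f_1\cdots f_n)^{-1}$. In this one weight, Theorem \ref{thm:main} recovers the hard Lefschetz theorem for the flag variety.
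\end{example}

\begin{example}
Let $X$ be the closure of the minimal nilpotent orbit of type $G_2$, so that $n=3$. It has no symplectic resolution, and we know of no quasimap space attached to it. The space $R^{2k}$ is the irreducible representation whose highest weight is $k$ times the highest root. Let $x$ and $y$ be the monomials $z^\gamma$ of the short and long simple roots. For $k\ge1$, Weyl's formula gives the coefficient of $\tau^{3-2k}$ in $\Upsilon$ as
\[
c_k=\frac{x^{3k}y^{2k}(1-x)+x^4y^{k+1}(1-x^2y)-x^{3k}y^{k+1}(1-xy)}
{(1-x)(1-y)(1-xy)(1-x^2y)(1-x^3y)(1-x^3y^2)} .
\]
Theorem \ref{thm:series} asserts that $c_1=c_2$, and that $c_k-c_{k+1}$ has nonnegative coefficients for all $k\ge2$. The first identity is immediate on expanding the numerators. The multiplicity of $[2]$ works out to be
\[ c_2-c_3=\frac{x^4y^3}{(1-xy)(1-x^3y^2)}\left(1+\frac{x}{1-x^2y}\right). \]
\end{example}

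\end{document}
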